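\documentclass{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{rema}{Remark}
\newenvironment{remark}{\begin{rema}\rm}{\end{rema}}
\newtheorem{exam}{Example}
\newenvironment{example}{\begin{exam}\rm}{\end{exam}}
\newenvironment{proof}{\medskip\par\noindent{\sc proof.}\ }{\hfill$\blacksquare$\par\medskip}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\Z}{\mathcal{Z}}
\newcommand{\IND}[1]{\mathbb{I}_{[#1]}}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\ul}{\underline}
\allowdisplaybreaks

\begin{document}

\title{Unrestricted minimization of $U$-statistics:\\
optimal sampling rates for ranking and dense optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
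\maketitle

\begin{abstract}
Ranking, clustering and constraint satisfaction ask for a labeling of
instances that minimizes an average loss over pairs or $m$-tuples. We study
the minimization of the corresponding $U$-statistic over \emph{all} labelings
of a sample of size $n$, where no uniform law of large numbers holds. For any
finite label set we prove that the empirical minimum converges at the optimal
rate $n^{-1/2}$. The best rate known was $n^{-1/4}$. This determines the sample
complexity of Max-Cut and of dense constraint satisfaction problems, and the
exponent in the first sampling lemma of graph limit theory. We also prove fast
rates: up to logarithms of $n$ and of the number of labels, the error is
$\sqrt{L^*/n}+1/n$, where $L^*$ is the optimal risk. This covers ranking over
all scoring functions and gives nearly optimal tolerant tests for colorability
and satisfiability. Finally, for pairwise losses, a simple procedure turns any
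labeling of the sample into a rule with nearly the same risk.
\end{abstract}

\section{Introduction}

Many problems of learning and of combinatorial optimization ask for a labeling
of instances that performs well on pairs. In ranking the label is a score, and
a pair is charged when it is put in the wrong order. In clustering and in
Max-Cut the label is a group. Cl\'emen\c{c}on, Lugosi, and Vayatis \cite{CLV08}
analyzed ranking through the fact that the empirical risk is a $U$-statistic.
For classes of finite {\sc vc} dimension they obtained the rate $n^{-1/2}$,
and rates close to $1/n$ under low-noise conditions. Their theory leaves out
the most direct procedure, which is to choose the best of all orderings, or
of all labelings, of the sample.

The value returned by this procedure has long been studied as the
\emph{sample complexity} of dense optimization problems. Goldreich,
Goldwasser, and Ron \cite{GGR98} showed that the maximum cut density of a
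graph can be estimated within $\epsilon$ from $\wt O(\epsilon^{-5})$ random
vertices. Alon, Fernandez de la Vega, Kannan, and Karpinski \cite{AVKK03}
obtained $O(\epsilon^{-4}\log(1/\epsilon))$ for all Boolean constraint
satisfaction problems of fixed arity. The logarithm was removed by Rudelson
and Vershynin \cite{RV07} for arity two, and by Mathieu and Schudy
\cite{MS08}. The same exponent appears as the error $n^{-1/4}$ in the first
sampling lemma of Borgs, Chayes, Lov\'asz, S\'os, and Vesztergombi
\cite{BCLSV08}, see \cite[Chapter 10]{Lov12}. The elementary lower bound is
$\epsilon^{-2}$, and to our knowledge the gap has remained open. When the
optimum is zero, samples of size $\wt O(1/\epsilon)$ are known to suffice
\cite{AK02,Soh12,BS23,BS24}, with a dependence on the number $q$ of labels
that is at least linear.

In this paper we close the gap. With $L^*$ and $L_n^*$ denoting the optimal
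risk and its empirical counterpart, we prove that
\[
0\le L^*-\E L_n^*\le \frac{C(m,q)}{\sqrt n}
\]
for every bounded loss of $m$ arguments. We also prove that
$|L_n^*-L^*|$ is at most of order $\sqrt{L^*/n}+1/n$, up to factors
polynomial in $m$, $\log q$ and $\log n$. The second bound interpolates
between the two regimes above, and it reduces the dependence on $q$ in the
zero-optimum case exponentially. Since $q$ may be as large as $n$, it applies
to rankings. Unrestricted minimization therefore has both the slow and the
fast rate of a class of bounded complexity.

The earlier arguments reduce the labelings to about $\exp(\epsilon^{-2})$
candidates and then pay another factor $\epsilon^{-2}$ in a union bound. We
use the minimax theorem instead. It reduces the problem to an ordinary
empirical process, formed from the \emph{cost} of the best label of each
instance. This cost is a Lipschitz function of an average, although the best
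label itself is not, so contraction and chaining apply without loss in the
exponent.

Section \ref{problem} describes the model. Section \ref{erm} contains the
minimax reduction and the rate $n^{-1/2}$, and Section \ref{fast} the fast
rates. Consequences for ranking, constraint satisfaction and the cut norm are
drawn in Section \ref{examples}. Section \ref{deviation} proves the deviation
inequality on which the fast rates rest. In Section \ref{extension} we
construct a rule from a labeled sample. Lower bounds are collected in the
Appendix.

\section{The labeling problem}\label{problem}

Let $X_1,\dots,X_n$ be independent with distribution $P$ on a measurable
space $\X$, and let $P_n$ be their empirical measure. Fix integers $q\ge2$
and $2\le m\le n$, and write $[q]=\{1,\dots,q\}$ and $\Z=\X\times[q]$. A
\emph{kernel} is a symmetric measurable function $\ell:\Z^m\to[0,1]$. We
write $\ell(\mu_1,\dots,\mu_m)$ for its integral against a product of
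probability measures. Points are identified with Dirac masses, and $\mu^j$
stands for $j$ copies of $\mu$.

A \emph{rule} $f$ assigns to each $x\in\X$, measurably, a probability
distribution on $[q]$. Let $P_f$ be the law of an instance drawn from $P$
together with a label drawn from $f$. The risk of $f$ and the optimal risk are
\[
L(f)=\ell(P_f^m),\qquad L^*=\inf_f L(f)~.
\]
A \emph{labeling} of the sample is a vector $a\in[q]^n$. Its empirical risk
and the empirical optimum are
\[
L_n(a)=\binom nm^{-1}\sum_{i_1<\dots<i_m}
\ell\bigl((X_{i_1},a_{i_1}),\dots,(X_{i_m},a_{i_m})\bigr),
\qquad L_n^*=\min_a L_n(a)~.
\]
Let $\wh P_a$ be the empirical measure of the pairs $(X_i,a_i)$. Among $m$
independent uniform indices there is a repetition with probability at most
$m^2/(2n)$, so
\begin{equation}\label{diag}
|\ell(\wh P_a^m)-L_n(a)|\le \frac{m^2}{2n}~.
\end{equation}
Throughout, $C$ and $c$ are positive universal constants whose values may
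change, and $\wt O$ hides logarithmic factors. A kernel is measurable for some
countably generated $\sigma$-field. Hence all suprema below may be taken over
countable sets, and no measurability problem arises.

One half of the comparison between $L_n^*$ and $L^*$ is classical.

\begin{proposition}\label{easy}
We have $\E L_n^*\le L^*$. For $\delta\in(0,1]$ and $\eta\in(0,1)$, with
probability at least $1-\eta$,
\[
L_n^*\le(1+\delta)L^*+\frac{Cm\log(1/\eta)}{\delta n}~.
\]
\end{proposition}

\begin{proof}
Label the sample independently by a nearly optimal rule $f$. The empirical
risk is then a $U$-statistic with mean $L(f)$, whose kernel has variance at
most $L(f)$. Apply Hoeffding's extension \cite{Hoe63} of Bernstein's
inequality, which holds with $\lfloor n/m\rfloor$ as the sample size.
\end{proof}

The difficulty is the opposite inequality. It says that the minimizer gains
little by adapting to the sample.

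\begin{remark}
{\sc (no uniform convergence.)} If $P$ has no atoms, a rule can be changed on
the sample without changing its risk. Thus the supremum of the difference
between empirical and true risks need not tend to zero, and the approach of
\cite{CLV08} is not available.
\end{remark}

\begin{example}\label{exrank}
{\sc (ranking.)} Let $\rho(x,x')\in[0,1]$ be the cost of placing $x$ below
$x'$. It may be the probability that $x$ is preferred to $x'$, or the output
of a pairwise rule that need not be transitive, as in \cite{CSS99}. For a
real scoring function $s$, possibly randomized independently for each
instance, put
\[
R(s)=2\,\E\,\rho(X_1,X_2)
\left(\IND{s(X_1)<s(X_2)}+\tfrac12\IND{s(X_1)=s(X_2)}\right),
\qquad R^*=\inf_sR(s)~.
\]
When $\rho$ is the preference probability, this is the ranking risk of
\cite{CLV08} with ties broken at random. Let $R_n^*$ be the least average
cost per pair among all $n!$ orderings of the sample. For a tournament,
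$R^*$ is the normalized size of a minimum feedback arc set.
\end{example}

\begin{example}\label{excsp}
{\sc (constraint satisfaction.)} Let $P$ be uniform on a set of $N$ variables
with values in $[q]$. Let $\ell$ be the cost of the constraints on an
$m$-tuple of distinct variables, and a constant on tuples with a repetition.
Then $L(f)$ is affine in each $f(x)$ separately, so $L^*$ is the normalized
cost of an optimal assignment. For a graph with edge set $E$, the kernel
$\IND{xx'\in E,\ \alpha=\alpha'}$ of $(x,\alpha)$ and $(x',\alpha')$ gives
the distance to $q$-colorability. With $q=2$, the kernel
$1-\IND{xx'\in E,\ \alpha\ne\alpha'}$ gives $L^*=1-2\,{\rm maxcut}/N^2$.
\end{example}

\begin{remark}
{\sc (what is observed.)} We assume that the kernel can be evaluated on any
instances that have been drawn. Noise attached independently to each pair is
also allowed, see Remark \ref{noise}. Noise attached to an instance, such as
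the response $Y_i$ in \cite{CLV08}, becomes part of that instance, and the
rules may then depend on it.
\end{remark}

\section{Empirical risk minimization}\label{erm}

For a bounded function $\phi$ on $\Z$, define the cost of the best label by
\[
\ul\phi(x)=\min_{\alpha\in[q]}\phi(x,\alpha)~.
\]
The following observation turns a uniform law for the functions $\ul\phi$
into a statement about all labelings at once.

\begin{proposition}\label{duality}
Let $\Phi$ be a convex, uniformly bounded set of measurable functions on $\Z$,
and let $\theta>0$. For every labeling $a$ there is a rule $f$ such that
\[
\sup_{\phi\in\Phi}\bigl(P_f\phi-\theta\wh P_a\phi\bigr)
\le\sup_{\phi\in\Phi}\bigl(P\ul\phi-\theta P_n\ul\phi\bigr)~.
\]
\end{proposition}

\begin{proof}
The rules form a convex, weak-$*$ compact subset of $L^\infty(P)^q$. The
expression $P_f\phi-\theta\wh P_a\phi$ is affine in $\phi$, and affine and
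weak-$*$ continuous in $f$. By Fan's minimax theorem \cite{Fan53}, the minimum
over $f$ and the supremum over $\phi$ may be exchanged. It remains to note
that $\min_fP_f\phi=P\ul\phi$ and $\wh P_a\phi\ge P_n\ul\phi$.
\end{proof}

This is the passage to support functions familiar from the law of large
numbers for random sets \cite{AV75}. The point is to choose $\Phi$ so large
that it contains a test function built from the unknown rule $f$ itself.

Fix weights $w_0,\dots,w_{m-1}\ge0$ with sum one. Draw $j$ with probability
$w_j$. Then draw independently $j$ points from $P$ and $m-1-j$ uniform indices
from $[n]$. Call the result $\omega$ and its law $\pi$. Note that $\pi$ does
not depend on the sample. Let $v(\omega)\in\X^{m-1}$ be obtained by replacing
each index $i$ by $X_i$. If $y(\omega,\cdot)$ is a probability distribution on
$[q]^{m-1}$ for each $\omega$, put
\begin{equation}\label{test}
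\phi_y(z)=\int\sum_{b\in[q]^{m-1}}y(\omega,b)\,
\ell\bigl(z,(v(\omega),b)\bigr)\,\pi(d\omega),\qquad z\in\Z,
\end{equation}
where $(v,b)$ denotes the $m-1$ points of $v$ labeled by $b$. The set
$\Phi_\ell$ of all these functions is convex. For every rule $f$ and every
labeling $a$ it contains
\[
\phi_{f,a}=\sum_{j=0}^{m-1}w_j\,\ell(\,\cdot\,,P_f^j,\wh P_a^{m-1-j})~.
\]
Writing $A_j=\ell(P_f^j,\wh P_a^{m-j})$, we have by symmetry
\begin{equation}\label{tele}
P_f\phi_{f,a}=\sum_{j=0}^{m-1}w_jA_{j+1},\qquad
\wh P_a\phi_{f,a}=\sum_{j=0}^{m-1}w_jA_j~.
\end{equation}

We state the first main result for several kernels, so that side constraints
on the labeling are also covered.

\begin{theorem}\label{slow}
Let $\ell_1,\dots,\ell_p$ be kernels with risks $L^{(s)}$ and empirical risks
$L_n^{(s)}$, and let
\[
D_n=\max_{a\in[q]^n}\ \inf_f\ \max_{s\le p}\,
\bigl|L^{(s)}(f)-L_n^{(s)}(a)\bigr|~.
\]
Then
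\[
\E D_n\le m2^{m+1}\sqrt{\frac{q\log(2pq^{m-1})}{n}}+\frac{m^2}{2n}~,
\]
and $D_n\le\E D_n+m\sqrt{\log(1/\eta)/(2n)}$ with probability at least
$1-\eta$. In particular, for a single kernel, $0\le L^*-\E L_n^*\le\E D_n$.
\end{theorem}

\begin{proof}
Take $w_j=1/m$, let $\Phi$ be the convex hull of the sets $\pm\Phi_{\ell_s}$,
and put $\Delta=\sup_{\phi\in\Phi}(P-P_n)\ul\phi$. Given $a$, let $f$ be the
rule of Proposition \ref{duality} with $\theta=1$. For each kernel,
(\ref{tele}) gives
\[
A_m-A_0=m\,(P_f-\wh P_a)\phi_{f,a}~.
\]
Both $\phi_{f,a}$ and $-\phi_{f,a}$ belong to $\Phi$, so
$|A_m-A_0|\le m\Delta$. Together with (\ref{diag}) this yields
\begin{equation}\label{Dn}
D_n\le m\Delta+\frac{m^2}{2n}~.
\end{equation}

The class $\Phi$ depends on the sample, so we enlarge it before symmetrizing.
(This device is common for data-dependent classes, see \cite{FGKLMS19}.) Let
$X_{n+1},\dots,X_{2n}$ be a second independent sample. Define $\pi'$ like
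$\pi$, but with indices uniform in $[2n]$. Let $\Phi'$ be the convex hull of
the functions $\pm\phi_y$ for all $p$ kernels, where now $\pi'$ replaces $\pi$
in (\ref{test}) and $y$ is only required to be nonnegative with
$\sum_by(\omega,b)\le2^{m-1}$. Since $\pi\le2^{m-1}\pi'$, we have
$\Phi\subset\Phi'$. Moreover, $\Phi'$ is unchanged when $X_i$ and $X_{n+i}$
are exchanged. With independent random signs $\sigma_i$, it follows that
\begin{align*}
\E\Delta
&\le\E\sup_{\phi\in\Phi'}\frac1n\sum_{i=1}^n
\bigl(\ul\phi(X_{n+i})-\ul\phi(X_i)\bigr)\\
&=\E\sup_{\phi\in\Phi'}\frac1n\sum_{i=1}^n
\sigma_i\bigl(\ul\phi(X_{n+i})-\ul\phi(X_i)\bigr)
\le\frac2n\,\E\sup_{\phi\in\Phi'}\sum_{i=1}^n\sigma_i\ul\phi(X_i)~.
\end{align*}

Now condition on all $2n$ points. Maurer's contraction inequality
\cite{Mau16} states that if $h$ is $1$-Lipschitz for the Euclidean norm of
$\mathbb R^q$ and $T\subset(\mathbb R^q)^n$ is bounded, then
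\[
\E\sup_{t\in T}\sum_i\sigma_ih(t_i)\le
\sqrt2\,\E\sup_{t\in T}\sum_{i,\alpha}\sigma_{i\alpha}t_{i\alpha}~,
\]
where the $\sigma_{i\alpha}$ are independent random signs. We apply it with
$h$ equal to the minimum of the coordinates:
\begin{align*}
\E_\sigma\sup_{\phi\in\Phi'}\sum_i\sigma_i\ul\phi(X_i)
&\le\sqrt2\,2^{m-1}\int\E_\sigma\max_{s,b}
\Bigl|\sum_{i,\alpha}\sigma_{i\alpha}\,
\ell_s\bigl((X_i,\alpha),(v(\omega),b)\bigr)\Bigr|\,\pi'(d\omega)\\
&\le\sqrt2\,2^{m-1}\sqrt{2nq\log(2pq^{m-1})}~.
\end{align*}
The last step is the maximal inequality for $pq^{m-1}$ Rademacher sums, each
with $nq$ coefficients in $[0,1]$. Substituting in (\ref{Dn}) proves the bound
on $\E D_n$.

Changing one observation changes $D_n$ by at most $m/n$, so the tail bound
follows from the bounded differences inequality \cite{McD89}. Finally,
$L^*\le L_n^*+D_n$, and Proposition \ref{easy} gives the other side.
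\end{proof}

The order $n^{-1/2}$ cannot be improved for any $m$ and $q$, see the
Appendix. The bound does not use the size of $L^*$, however, and it grows like
$\sqrt q$. Both defects are removed in the next section, at the price of
logarithmic factors.

\section{Fast rates}\label{fast}

In \cite{CLV08} fast rates come from a bound on the variance of the first
term of Hoeffding's decomposition. Here the role of that term is played by
$\ul\phi$, and the variance bound follows from nonnegativity alone. For
$\eta\in(0,1]$ put
\[
\Gamma_\eta=\log q\,\bigl(m\log q\,\log^2n+\log(1/\eta)\bigr)~.
\]
The tool we need is a relative deviation inequality for $\Phi_\ell$. It is
proved in Section \ref{deviation}.

\begin{theorem}\label{fastthm}
Let $\delta\in(0,1]$ and $\eta\in(0,1)$. With probability at least $1-\eta$,
for every labeling $a\in[q]^n$ there is a rule $f$ such that
\[
L(f)\le(1+\delta)L_n(a)+\frac{Cm^2\Gamma_\eta}{\delta n}~.
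\]
\end{theorem}

\begin{proof}
Let $\theta=1+\delta/(2m)$, so that $\theta^m\le1+\delta\le2$. Choose $w_j$
proportional to $\theta^{-j}$. Then $w_{m-1}\ge1/(2m)$. By Theorem
\ref{devthm}, with probability at least $1-\eta$,
\[
\Delta=\sup_{\phi\in\Phi_\ell}\bigl(P\ul\phi-\theta P_n\ul\phi\bigr)
\le\frac{Cm\Gamma_\eta}{\delta n}~.
\]
Given $a$, take $f$ from Proposition \ref{duality}. Since
$\theta w_j=w_{j-1}$ for $j\ge1$, the sums in (\ref{tele}) telescope:
\[
w_{m-1}A_m-\theta w_0A_0=P_f\phi_{f,a}-\theta\wh P_a\phi_{f,a}\le\Delta~.
\]
Thus $L(f)=A_m\le\theta^mA_0+2m\max(\Delta,0)$, and (\ref{diag}) completes the
proof.
\end{proof}

\begin{corollary}\label{fastcor}
With probability at least $1-2\eta$,
\[
|L_n^*-L^*|\le C\left(\sqrt{\frac{L^*m^2\Gamma_\eta}{n}}
+\frac{m^2\Gamma_\eta}{n}\right)~.
\]
\end{corollary}

\begin{proof}
Put $\kappa=m^2\Gamma_\eta/n$. Theorem \ref{fastthm} and Proposition
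\ref{easy} give $|L_n^*-L^*|\le\delta L^*+C\kappa/\delta$. Take
$\delta=\min(1,\sqrt{\kappa/L^*})$.
\end{proof}

For fixed $m$ and $\eta$, the worst case of this bound is of order
$\log q\,\log n/\sqrt n$. The factor $\log q$ is necessary, by Proposition
\ref{lowq}. We do not know whether the factor $\log n$ is needed when $q$
grows.

\begin{remark}\label{noise}
{\sc (noisy comparisons.)} Let $m=2$. Suppose that, given the sample, each
pair yields independently a random table of losses in $[0,1]$ whose mean is
given by $\ell$. Let $L_n'(a)$ be the observed empirical risk. By Chernoff's
bound and a union bound over the $q^n$ labelings, with probability at least
$1-\eta$,
\[
|L_n'(a)-L_n(a)|\le\delta L_n(a)+
\frac{C(n\log q+\log(2/\eta))}{\delta n^2}\qquad\mbox{for all }a.
\]
Hence Theorem \ref{fastthm} and Corollary \ref{fastcor} also hold for $L_n'$,
after a change of constants.
\end{remark}

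\section{Examples}\label{examples}

\subsection{Ranking over all scoring functions}

We return to Example \ref{exrank}. No complexity bound, smoothness or
transitivity is assumed.

\begin{corollary}\label{rankcor}
For every cost function $\rho$ and every $P$, with probability at least
$1-2/n$,
\[
|R_n^*-R^*|\le C\left(\sqrt{\frac{R^*\log^4n}{n}}+\frac{\log^4n}{n}\right)~.
\]
\end{corollary}

\begin{proof}
Take $q=n$. Let $\ell((x,\alpha),(x',\alpha'))$ equal $\rho(x,x')$ if
$\alpha<\alpha'$, equal $\rho(x',x)$ if $\alpha>\alpha'$, and equal the
average of the two if $\alpha=\alpha'$. Every ordering of the sample is a
labeling. Every rule is a randomized scoring function with $R(f)=L(f)$. So
Theorem \ref{fastthm} with $\eta=1/n$ gives
$R^*\le(1+\delta)R_n^*+C\log^4n/(\delta n)$.

Conversely, order the sample by a nearly optimal scoring function, with ties
broken by independent uniform variables. The argument of Proposition
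\ref{easy} gives $R_n^*\le(1+\delta)R^*+C\log n/(\delta n)$. Choose $\delta$
as in Corollary \ref{fastcor}.
\end{proof}

The same proof applies to losses that depend on the relative order of $m$
instances, the general framework proposed in \cite{CLV08}, with $\log^4n$
replaced by $m^3\log^4n$. A scoring function attaining the rate, up to
logarithms, is constructed in Section \ref{extension} for $m=2$.

\subsection{Max-Cut and constraint satisfaction}

In Example \ref{excsp}, $L_n^*$ is the optimum of the problem induced on $n$
randomly drawn variables.

\begin{corollary}\label{cspcor}
Let $\epsilon,\delta\in(0,1)$. The following statements hold for any number
$N$ of variables.
\begin{enumerate}
\item[(i)] For fixed $m$ and $q$, a sample of size $n=O(\epsilon^{-2})$ gives
$|L_n^*-L^*|\le\epsilon$ with probability at least $2/3$. For Max-Cut,
$0\le L^*-\E L_n^*\le29/\sqrt n$.
\item[(ii)] If $n/\log^2n\ge Cm^3\log^2q/(\delta^2\epsilon)$, then
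$|L_n^*-L^*|\le\delta\max(L^*,\epsilon)$ with probability at least $2/3$.
\end{enumerate}
\end{corollary}

\begin{proof}
Part (i) follows from Theorem \ref{slow} and the bounded differences
inequality for $L_n^*$. Part (ii) is Corollary \ref{fastcor} with $\eta=1/6$.
\end{proof}

Part (i) improves the sample size $O(\epsilon^{-4})$ of
\cite{AVKK03,RV07,MS08}. For Max-Cut it uses $O(\epsilon^{-2})$ vertices and
$O(\epsilon^{-4})$ edge queries. By Proposition \ref{lowcut}, the first bound
is optimal among all algorithms and the second among nonadaptive ones. Theorem
\ref{slow} also controls all part sizes and edge densities of a partition
simultaneously, as required in the general partition problem of \cite{GGR98}.

Part (ii) is a tolerant test. It distinguishes $L^*\le\epsilon$ from
$L^*\ge(1+\delta)\epsilon$ with $\wt O(m^3\log^2q/(\delta^2\epsilon))$
variables. For the non-tolerant problem of distinguishing $L^*=0$ from
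$L^*\ge\epsilon$, the best bounds we know are those of Blais and Seth:
$\wt O(q/\epsilon)$ for $q$-colorability \cite{BS23} and
$\wt O(qm^3/\epsilon)$ for satisfiability \cite{BS24}. Here $q$ is replaced by
$\log^2q$. For bipartiteness, a gap factor slightly above $2$ was obtained in
\cite{GMRS22} with $\wt O(\epsilon^{-3})$ queries. Part (ii) gives any fixed
factor above $1$ with $\wt O(\epsilon^{-2})$ queries. Sampling theorems for
large alphabets, with an unspecified power of $1/\epsilon$, appear in
\cite{BHHS11,AIM14}.

\subsection{The cut norm}

Let $U:[0,1]^2\to[-1,1]$ be symmetric and measurable, and let $P$ be uniform
on $[0,1]$. Put
\[
\|U\|_\square=\sup_{S,T\subset[0,1]}\Bigl|\int_{S\times T}U\Bigr|,\qquad
\|U_n\|_\square=\max_{S,T\subset[n]}\frac1{n^2}
\Bigl|\sum_{i\in S,\,j\in T,\,i\ne j}U(X_i,X_j)\Bigr|~.
\]
The first sampling lemma \cite{BCLSV08,Lov12} bounds
$\|U_n\|_\square-\|U\|_\square$ by a multiple of $n^{-1/4}$. An error
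$n^{-1/2}$ is available from \cite{RV07}, but only with a constant factor in
front of $\|U\|_\square$.

\begin{corollary}
For all $n\ge2$,
\[
-\frac1n\le\E\|U_n\|_\square-\|U\|_\square\le\frac{100}{\sqrt n}~.
\]
\end{corollary}

\begin{proof}
For the left inequality, restrict fixed sets $S,T$ to the sample. For the
right one, use the four labels $(s,t)\in\{0,1\}^2$ and the kernel
$\frac12+\frac14U(x,x')(st'+s't)$. Every rule satisfies
$|L(f)-\frac12|\le\frac12\|U\|_\square$, while
$\max_a|L_n(a)-\frac12|\ge\frac12\|U_n\|_\square$. Hence
$\|U_n\|_\square\le\|U\|_\square+2D_n$. Apply Theorem \ref{slow} with $m=2$,
$q=4$ and $p=1$.
\end{proof}

The exponent is optimal. For a step function with independent random signs on
a very fine grid, $\|U\|_\square$ is nearly zero, while $\E\|U_n\|_\square$ is
of order $n^{-1/2}$.

\section{A relative deviation inequality}\label{deviation}

This section proves the inequality used in Theorem \ref{fastthm}. The proof
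combines Maurey's empirical method \cite{Pis81}, as used for voting
classifiers in \cite{SFBL98}, with chaining. Bounds of this form for fixed
classes are known as optimistic rates, see \cite{SST10}. Here the class
depends on the sample, and we approximate the minimum over labels directly.

\begin{theorem}\label{devthm}
Fix any weights $w_j$ and any $\delta\in(0,1]$, and let
\[
\Delta=\sup_{\phi\in\Phi_\ell}\bigl(P\ul\phi-(1+\delta)P_n\ul\phi\bigr)~.
\]
Then $\E\Delta\le C\Gamma_1/(\delta n)$. For every $\eta\in(0,1)$, with
probability at least $1-\eta$, $\Delta\le C\Gamma_\eta/(\delta n)$.
\end{theorem}

\begin{proof}
Let $B$ be an event determined by the sample, with $\Prob(B)=\eta>0$, and
write $\E_B$ for expectation conditional on $B$. We show that
\begin{equation}\label{goal}
\E_B\Delta\le\frac{C\Gamma_\eta}{\delta n}~.
\end{equation}
The sure event gives the first claim. For the second, apply (\ref{goal}) to
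the event that $\Delta$ exceeds the stated bound, and note that $\Gamma_\eta$
decreases in $\eta$.

Choose $\phi=\phi_y\in\Phi_\ell$, measurably in the sample, attaining the
supremum up to $1/n$. Put $\psi=\ul\phi$ and $r=\E_B(P+P_n)\psi$.

\medskip\noindent{\bf First step: approximation by sampling.}
Given the sample, draw independent pairs $(\omega_s,b_s)$, $s\ge1$, with
$\omega_s\sim\pi$ and $b_s\sim y(\omega_s,\cdot)$. The sequence $(\omega_s)$
is independent of the sample, although the labels $b_s$ are not. Define
\[
\phi_t(z)=\frac1t\sum_{s=1}^t\ell\bigl(z,(v(\omega_s),b_s)\bigr),\qquad
\psi_t(x)=\min_\alpha\phi_t(x,\alpha)~.
\]
We claim that, for every $x$,
\begin{equation}\label{var}
\E\bigl[(\psi_t(x)-\psi(x))^2\mid X_1,\dots,X_n\bigr]
\le\frac{(3+2\log q)\,\psi(x)}{t}\le\frac{7\psi(x)\log q}{t}~.
\end{equation}
Indeed, $\phi_t(x,\alpha)$ is conditionally an average of $t$ independent
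variables in $[0,1]$, with mean $\phi(x,\alpha)\ge\psi(x)$. Using a label that
minimizes $\phi(x,\cdot)$ shows that the positive part of $\psi_t(x)-\psi(x)$
has second moment at most $\psi(x)/t$.

The negative part vanishes if $\psi(x)=0$. Otherwise, multiply the summands of
$\phi_t(x,\alpha)$ by $\psi(x)/\phi(x,\alpha)\le1$, so that their mean becomes
$\psi(x)$. Chernoff's lower tail bound and a union bound over $\alpha$ show
that $\psi(x)-\psi_t(x)>u$ has conditional probability at most
$q\exp(-tu^2/(2\psi(x)))$. By integration, the negative part has second moment
at most $2\psi(x)(1+\log q)/t$. This proves (\ref{var}).

Let $K=\lceil\log_2n\rceil$, $d_0=\psi_1$, and $d_k=\psi_{2^k}-\psi_{2^{k-1}}$
for $1\le k\le K$. Since $B$ is determined by the sample, (\ref{var}) gives
\begin{equation}\label{vk}
V_k:=\E_B(P+P_n)d_k^2\le42\cdot2^{-k}\,r\log q,\qquad0\le k\le K.
\end{equation}
For $k=0$ we used that $\psi_1^2\le\psi_1$ and that $\psi_1(x)$ has
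conditional mean at most $\psi(x)$. Also, by (\ref{var}) and the
Cauchy--Schwarz inequality,
\begin{equation}\label{rest}
\E_B(P-P_n)(\psi-\psi_{2^K})\le\sqrt{14\,r\log q/n}~.
\end{equation}

\medskip\noindent{\bf Second step: one link of the chain.}
Fix $k$. Let $I\subset[n]$ be the set of indices that occur in
$\omega_1,\dots,\omega_{2^k}$, so that $|I|\le m2^k$. Condition on these
$\omega_s$ and on $(X_i)_{i\in I}$. The remaining $X_i$ are still independent
with law $P$. The function $d_k$ is now determined by $b_1,\dots,b_{2^k}$, so
it belongs to a fixed family of at most $q^{m2^k}$ functions.

We use the inequality $e^{u-u^2/2}\le1+u+u^2/2$, valid for all real $u$, as in
\cite{BT08}. It implies that, for a fixed bounded function $d$ and
$\lambda>0$, the variable
\[
\xi(d)=\sum_{i\notin I}\Bigl(\lambda\bigl(Pd-d(X_i)\bigr)
-\frac{\lambda^2}2\bigl(Pd^2+d(X_i)^2\bigr)\Bigr)
\]
has conditional exponential moment at most one. Summing over the family and
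removing the conditioning, we get $\E e^{\xi(d_k)}\le q^{m2^k}$. By Jensen's
inequality,
\[
\E_B\,\xi(d_k)\le H_k:=m2^k\log q+\log(1/\eta)~.
\]
Therefore
\[
\E_B\frac1n\sum_{i\notin I}\bigl(Pd_k-d_k(X_i)\bigr)
\le\inf_{\lambda>0}\Bigl(\frac{H_k}{\lambda n}+\frac{\lambda V_k}2\Bigr)
=\sqrt{\frac{2H_kV_k}n}~.
\]
For the indices in $I$, the Cauchy--Schwarz inequality gives
\[
\frac1n\sum_{i\in I}\bigl|Pd_k-d_k(X_i)\bigr|
\le\sqrt{\frac{2|I|}n}\,\sqrt{(P+P_n)d_k^2}~.
\]
Since $|I|\le2H_k$, the two estimates add up to
\begin{equation}\label{link}
\E_B(P-P_n)d_k\le4\sqrt{H_kV_k/n}~.
\end{equation}

\medskip\noindent{\bf Third step: summation.}
Combining (\ref{vk}), (\ref{rest}) and (\ref{link}),
\begin{align*}
\E_B(P-P_n)\psi
&\le C\sqrt{\frac{r\log q}n}\,\sum_{k=0}^K
\Bigl(\sqrt{m\log q}+2^{-k/2}\sqrt{\log(1/\eta)}\Bigr)\\
&\le C\sqrt{\frac{r\Gamma_\eta}n}
\le\frac{\delta r}3+\frac{C\Gamma_\eta}{\delta n}~.
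\end{align*}
Recall that $r=\E_BP\psi+\E_BP_n\psi$. Since
$(1+\delta/3)/(1-\delta/3)\le1+\delta$, rearranging gives
\[
\E_BP\psi\le(1+\delta)\,\E_BP_n\psi+\frac{C\Gamma_\eta}{\delta n}~,
\]
which proves (\ref{goal}).
\end{proof}

\section{From a labeled sample to a rule}\label{extension}

The rule in Theorem \ref{fastthm} depends on $P$. We now show, for $m=2$, how
to compute a comparable rule from $O(n\log n)$ observations. The procedure is
related to the greedy algorithm of Mathieu and Schudy \cite{MS08}. Their
analysis starts from a seed labeled according to an optimal solution, which is
found by trying all labelings of the seed. Here any labeling will do.

Start with $n$ slots containing $z_i=(X_i,a_i)$, where $a$ may be any function
of the sample. Repeat the following step $T=\lceil n\log n\rceil$ times.
\begin{quote}
Let $g$ be the deterministic rule that gives $x$ a label $\alpha$ minimizing
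$\sum_{i=1}^n\ell((x,\alpha),z_i)$. Choose a slot uniformly at random and draw
a new instance $X$ from $P$. Replace the content of the slot by $(X,g(X))$,
and attach $g$ to the slot in place of any earlier rule.
\end{quote}
Slots that were never chosen receive a constant rule. The output $\wh f$ is
the average of the $n$ attached rules. To label a point, $\wh f$ picks a slot
at random and compares the point with $n$ stored instances.

\begin{theorem}\label{extthm}
For every $\delta\in(0,1]$,
\[
\E L(\wh f)\le(1+\delta)\,\E L_n(a)+\frac{C\log^2q\,\log^4n}{\delta n}~.
\]
\end{theorem}

\begin{proof}
Let $M_t=n^{-2}\sum_{i\ne j}\ell(z_i,z_j)$, computed after $t$ steps, so that
$M_0\le L_n(a)$. We first show that $\E M_t$ grows slowly, and then compare
$L(\wh f)$ with $M_T$.

Put $\phi=n^{-1}\sum_i\ell(\cdot,z_i)$, computed after $t$ steps. Deleting a
random slot decreases $M_t$ by $2M_t/n$ on average. The insertion increases it
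by at most $2P\ul\phi/n$ on average. Thus
\[
\E M_{t+1}\le\E M_t+\frac2n\bigl(\E P\ul\phi-\E M_t\bigr)~.
\]
The unlabeled contents of the slots are an independent sample from $P$ at
every time. The function $\phi$ belongs to the class $\Phi_\ell$ of that
sample, with $w_0=1$. The average of $\ul\phi$ over that sample is at most
$n^{-1}\sum_i\phi(z_i)\le M_t+1/n$. Theorem \ref{devthm}, applied with
$\delta'=\delta/(20\log n)$, therefore gives
\[
\E P\ul\phi\le(1+\delta')\,\E M_t+\frac{C\log^2q\,\log^2n}{\delta'n}~.
\]
Iterating, and using $2T/n\le4\log n$, we obtain
\begin{equation}\label{drift}
\E M_T\le e^{\delta/5}\,\E L_n(a)+\frac{C\log^2q\,\log^4n}{\delta n}~.
\end{equation}

Now condition on the sequence of chosen slots. Suppose that $k$ distinct slots
were chosen, and number them in the order of their last replacement. Let $g_i$
and $\zeta_i$ be the final rule and content of the $i$th one, and put
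$\mu_i=P_{g_i}$. Given the history before that last replacement, $\zeta_i$ has
law $\mu_i$.

Let $\lambda=\delta/4$ and $\kappa=1-e^{-\lambda}$. A variable $Y$ with values
in $[0,1]$ satisfies $\E e^{-\lambda Y}\le e^{-\kappa\E Y}$. By successive
conditioning, for every fixed $z\in\Z$ and $j\le k$,
\[
\E\exp\Bigl(\sum_{i<j}\bigl(\kappa\,\ell(\mu_i,z)
-\lambda\,\ell(\zeta_i,z)\bigr)\Bigr)\le1~.
\]
So, for each $x$, the maximum of the exponent over the $q$ points
$z=(x,\alpha)$ has expectation at most $\log q$. Take $\alpha=g_j(x)$ and
integrate over $x$ with respect to $P$. This gives
\[
\kappa\sum_{i<j}\E\,\ell(\mu_i,\mu_j)
\le\lambda\sum_{i<j}\E\,\ell(\zeta_i,\mu_j)+\log q
=\lambda\sum_{i<j}\E\,\ell(\zeta_i,\zeta_j)+\log q~.
\]
Sum over $j$, multiply by $2/(\kappa n^2)$, and use
$\lambda/\kappa\le e^{\lambda}$. The remaining terms of $L(\wh f)$ are the
diagonal ones and those that involve an unchosen slot. They contribute at most
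$1/n+2(n-k)/n$. Removing the conditioning, we have
$\E(n-k)=n(1-1/n)^T\le1$, and hence
\[
\E L(\wh f)\le e^{\delta/4}\,\E M_T+\frac{C\log q}{\delta n}~.
\]
Together with (\ref{drift}) and $e^{9\delta/20}\le1+\delta$, this proves the
theorem.
\end{proof}

The procedure does not depend on $\delta$, so $\delta$ may be optimized. For
ranking, take the kernel from the proof of Corollary \ref{rankcor} and start
from an optimal ordering of the sample. Since $\E R_n^*\le R^*$, we obtain the
following counterpart of the risk bounds of \cite{CLV08}.

\begin{corollary}
For every cost function $\rho$ and every $P$, the resulting randomized scoring
function $\wh s$ satisfies
\[
\E R(\wh s)-R^*\le C\left(\sqrt{\frac{R^*\log^6n}n}+\frac{\log^6n}n\right)~.
\]
\end{corollary}

Apart from the choice of $a$, the procedure runs in time polynomial in $n$ and
$q$. If $\rho(x,x')+\rho(x',x)=1$, an ordering within a factor $1+\delta$ of
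the optimum can be found in polynomial time for each fixed $\delta$
\cite{KS07}. Theorem \ref{extthm} carries this guarantee over to new
instances.

\section*{Appendix: Lower bounds}

The order $\sqrt{L^*/n}$ is unavoidable for any estimator when
$1/n\le L^*\le1/2$. Indeed, if $\X=\{0,1\}$ and the kernel is the average of
its $m$ instances, then $L^*$ is the mean of a Bernoulli variable. The next
statement, whose proof uses standard arguments, shows that Max-Cut is no
easier.

\begin{proposition}\label{lowcut}
Suppose that an algorithm estimates $2\,{\rm maxcut}/N^2$ within $\epsilon$,
with probability at least $2/3$, for every graph on $N$ vertices. If
$\epsilon$ is small and $N$ is large enough in terms of $\epsilon$, then it
inspects at least $c\epsilon^{-2}$ vertices in the worst case. If it is
nonadaptive, it makes at least $c\epsilon^{-4}$ edge queries.
\end{proposition}

\begin{proof}
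Put each vertex in a clique independently with probability $\beta$, and leave
the other vertices isolated. The target is $\beta^2/2+o(1)$. So the algorithm
distinguishes $\beta=1/2$ from $\beta=1/2+10\epsilon$, which requires
$c\epsilon^{-2}$ Bernoulli observations.

For the second claim, let $\gamma=12\epsilon$. Compare the uniform random graph
with the graph in which $uv$ is an edge with probability
$(1-\gamma\sigma_u\sigma_v)/2$, for hidden random signs $\sigma_u$. The target
is $1/4+o(1)$ in the first case and at least $1/4+3\epsilon-o(1)$ in the
second. Fix a set $F$ of $Q$ queried pairs, and put
$S=\sum_{uv\in F}\sigma_u\sigma_v$. The $\chi^2$-divergence between the two
laws of the answers is
\[
\E\prod_{uv\in F}(1+\gamma^2\sigma_u\sigma_v)-1\le\E e^{\gamma^2S}-1
\le\sum_{k\ge2}\bigl(e\gamma^2\sqrt Q\bigr)^k~.
\]
Here we used $\E S=0$ and the hypercontractive bound
$\|S\|_k\le(k-1)\sqrt Q$, see \cite[Chapter 9]{OD14}. The divergence is small
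unless $Q\ge c\epsilon^{-4}$.
\end{proof}

Finally, we show that the factor $\log q$ in Corollary \ref{fastcor} is needed.
In particular, a sample size proportional to $\log q$ does not suffice for
constant accuracy. The construction borrows the idea of the Merlin--Arthur
communication protocol of Aaronson and Wigderson \cite{AW09}.

\begin{proposition}\label{lowq}
For $m=2$ and every $q\ge2$ there are $P$ and $\ell$ such that, for all
$n\ge2$,
\[
L^*-\E L_n^*\ge c\,\min\left(1,\frac{\log q}{\sqrt n}\right)~.
\]
\end{proposition}

\begin{proof}
Let $t=\lfloor\log_2q\rfloor$. Identify the labels with the strings in
$\{0,1\}^t$, treating any extra labels as copies of one string. With
probability $1/2$ an instance is a uniform triple
$(i,j,\beta)\in[t]^2\times\{0,1\}$. Otherwise it is a uniform string
$v\in\{0,1\}^t$. The kernel vanishes on two instances of the same kind. For a
triple labeled $\alpha$ and a string labeled $b$ it equals
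\[
\tfrac14\IND{\alpha_j\ne\beta}+\tfrac12\IND{\langle\alpha,v\rangle\ne b_i}~,
\]
where the inner product is taken modulo $2$.

Consider a deterministic rule, and the labels it gives to $(i,j,0)$ and
$(i,j,1)$. If they coincide, one of the two triples pays $1/4$. If they
differ, their inner products with $v$ differ for half of the strings $v$. In
both cases the two triples together pay at least $1/4$, on average over $v$.
A random pair of instances is of mixed kind with probability $1/2$, so the
risk is at least $1/16$. By linearity this also holds for randomized rules,
and $L^*\ge1/16$.

Suppose that the sample contains $N_1$ triples and $N_2$ strings, and that
$(i,j,\beta)$ occurs $N_{ij\beta}$ times. Let $W$ be the binary $t\times t$
matrix in which $W_{ij}$ is the more frequent value of $\beta$ at $(i,j)$.
Label $(i,j,\beta)$ by the $i$th row of $W$, and label $v$ by $Wv$. The second
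term of the kernel then vanishes. With $D=\sum_{i,j}|N_{ij0}-N_{ij1}|$, we get
\[
\E L_n^*\le\binom n2^{-1}\frac{\E\,N_2(N_1-D)}8
=\frac1{16}-\binom n2^{-1}\frac{\E\,N_2D}8~.
\]
Given $N_1$, each difference $N_{ij0}-N_{ij1}$ has second moment
$\mu=N_1/t^2$ and fourth moment at most $\mu+3\mu^2$. By H\"older's
inequality, its mean absolute value is at least $\min(\mu,\sqrt\mu)/2$. With
probability bounded away from zero, both $N_1$ and $N_2$ are at least $n/4$.
Hence $\E N_2D\ge cn\min(n,t\sqrt n)$, as required.
\end{proof}

\end{document}
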